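# Local times and level sets of the Takagi and Weierstrass functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W(x)=\sum_{n\ge0}\lambda^n\phi(b^nx)$, where $b\ge2$ is an integer, $1/b<\lambda<1$, and $\phi$ is any Lipschitz function of period one. We prove that either $W$ is Lipschitz, or its occupation measure is equivalent to Lebesgue measure on its range and almost every level set has Hausdorff dimension $1+\log_b\lambda$. In particular, the Takagi and Weierstrass functions have local times for all these parameters. The proof rests on an elementary decoupling inequality in $L^p$ with $p$ close to $1$. The same inequality gives the positive-length part of Marstrand's theorem for every uniformly perfect measure of directions. It also shows that every projection of a strongly irreducible, proximal planar self-affine measure of correlation dimension greater than one is absolutely continuous.

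## 1. Introduction

Fix an integer $b\ge2$, a number $\lambda=b^{-H}$ with $0<H<1$, and a Lipschitz function $\phi:\mathbb R\to\mathbb R$ of period one. The function

$$W(x)=\sum_{n\ge0}\lambda^n\phi(b^nx)$$

is $H$-Hölder. The choice $\phi(x)=\cos2\pi x$ gives the Weierstrass function. The choice $b=2$, $\phi(x)=\operatorname{dist}(x,\mathbb Z)$ gives the Takagi family $T_\lambda$.

The *occupation measure* of $f:[0,1]\to\mathbb R$ is the image $f_*\mathcal L$ of Lebesgue measure. If it has a density, that density is the *local time* of $f$.

Lagarias and Maddock [LM] studied the critical Takagi function $T_{1/2}$. They showed that the level set through a random abscissa is uncountable, whereas the level set at a random ordinate is finite by Buczolich's theorem [Bu]. The two notions of a typical level disagree because the occupation measure is singular. They also pointed out that level sets depend strongly on the parameter [LM, §1.3].

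For $\lambda<1/2$ the function $T_\lambda$ is Lipschitz, so almost every level set is finite. The remaining range $\lambda>1/2$ belongs to a problem posed by Geman and Horowitz in 1980 [GH]: decide which explicit nonrandom functions, for instance Fourier series, have local times.

### Previous results

*Graphs.* The graph of $W$ is known to have dimension $2-H$ in the following cases.

- For the Weierstrass function this is due to Shen [Sh], following Barański, Bárány and Romanowska [BBR].
- For $T_\lambda$ it is due to Bárány, Hochman and Rapaport [BHR].
- For non-Lipschitz $W$ it was proved by Ren and Shen [RS] when $\phi$ is analytic, and by Li, Pan, Tong and Xu [LPTX] when $\phi\in C^r$, $r>1$.
- Real bases were recently treated by Iuzhakov for the cosine and by Liu for analytic $\phi$; see [Liu].

These theorems do not give absolute continuity of the occupation measure, or a lower bound for the level set at a random ordinate.

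*Local times and level sets.* Imkeller, Menoukeu Pamen and Proske [IMP] obtained square-integrable local times for Takagi curves with $\lambda=2^{-1/m}$, $m\ge7$, and for drifted Takagi curves for almost every $\lambda$.

Anttila, Bárány and Käenmäki bounded all slices of $T_\lambda$ in terms of its Assouad dimension [ABK1]. They conjectured that, for a prevalent $\phi$, almost every level in the range of $W$ has dimension $1-H$ [ABK2, Conjecture 1.7]. Buczolich, Käenmäki and Maga [BKM] proved that a prevalent $W$ has a local time and that a positive-measure set of levels has dimension $1-H$. Prevalence gives no information about a specified $\phi$, and I know of no earlier proof of a local time for the classical Weierstrass function.

### New results

**Theorem 1.** *Suppose that $W$ is not Lipschitz. Let $g:[0,1]\to\mathbb R$ be any Lipschitz function, and put $f=W+g$ on $[0,1]$.*

*(a) The function $f$ has a local time $\ell$. It is positive almost everywhere on $f([0,1])$, and $\int\ell\log^A(2+\ell)<\infty$ for every $A>0$.*

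*(b) If $\phi'$ agrees almost everywhere with a Riemann integrable function, then $\ell\in L^q$ for some $q>1$ independent of $g$.*

*(c) For Lebesgue-almost every $y\in f([0,1])$,*
$$\dim_H f^{-1}(y)=\dim_B f^{-1}(y)=1-H.$$

*(d) The graph of $f$ has Hausdorff dimension $2-H$.*

For the cosine and for $\operatorname{dist}(x,\mathbb Z)$, all terms of $W(b^{-l})-W(0)$ have the same sign. Hence $|W(b^{-l})-W(0)|\ge c\lambda^l$, and $W$ is not Lipschitz. So (a)–(d) hold for the Weierstrass and Takagi functions for **every** integer $b\ge 2$ and **every** $\lambda\in(1/b,1)$. Linear $g$ gives slices in every nonvertical direction.

Thus the Lagarias–Maddock discrepancy disappears as soon as $\lambda>1/2$. A random abscissa and a random ordinate then both produce a level set of dimension $\log_2(2\lambda)$.

The functions $\phi$ for which $W$ is Lipschitz form a proper Borel linear subspace, whose complement is prevalent. So (c) proves the almost-every-level conjecture of [ABK2] and identifies its exceptional set exactly. Part (d) extends the dimension dichotomy of [RS, LPTX] to all Lipschitz $\phi$. The proof uses none of the results above.

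The method also gives two projection theorems. Write $\pi_v(z)=\langle v,z\rangle$ and $I_s(\mu)=\iint|z-z'|^{-s}\,d\mu\,d\mu$. A probability measure $\nu$ on the space of directions $\mathbb P^1=\mathbb R/\pi\mathbb Z$ is *uniformly perfect* if there are $D>1$ and $\alpha,r_0>0$ such that closed balls satisfy

$$\nu(B(e,r/D))\le(1-\alpha)\,\nu(B(e,r))\qquad(e\in\mathbb P^1,\ 0<r\le r_0).\tag{1}$$

Examples include Ahlfors regular measures of arbitrarily small positive dimension.

**Theorem 2.** *Let $\nu$ be uniformly perfect. Let $\mu$ be a compactly supported probability measure on $\mathbb R^2$ with $I_s(\mu)<\infty$ for some $s>1$. Then $\pi_e\mu$ is absolutely continuous for $\nu$-almost every $e$, and $\int\|\pi_e\mu\|_q^q\,d\nu(e)<\infty$ for some $q>1$.*

*In particular, a planar Borel set of Hausdorff dimension greater than one has projections of positive length in $\nu$-almost every direction.*

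Cohen, Shmerkin, Wang and Zakharov [CSWZ], building on Orponen and Shmerkin [OS], proved that these projections have dimension one. Positive length was known under the condition $s+\dim\nu>2$, by Falconer's exceptional set estimate [Fa].

**Theorem 3.** *Let $\mu$ be the self-affine measure of finitely many invertible contractions $z\mapsto A_iz+t_i$ of $\mathbb R^2$, with weights $p_i>0$. Assume that the semigroup generated by the $A_i^T$ preserves no finite union of lines and contains a matrix with a simple dominant eigenvalue. If $I_s(\mu)<\infty$ for some $s>1$, then every projection $\pi_e\mu$ is absolutely continuous, and $\sup_e\|\pi_e\mu\|_q<\infty$ for some $q>1$.*

Algom, Rodriguez Hertz and Wang [ARW] proved absolute continuity when $s$ and the Frostman dimension of the Furstenberg measure sum to more than two. Theorem 3 removes that condition. For this class of planar systems it answers a question of Jin and Sahlsten [JS].

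We do not treat non-integer $b$, and we make no claim that $\ell$ is bounded.

### Method

We estimate the part of the occupation measure near a frequency $\xi$ by merging short pieces of the graph into longer ones. Translating $x$ by a multiple of $b^{-k}$ changes $W$ only by a Lipschitz function. For suitable $k$, this rotates the contributions of different pieces by different phases. At a given height, either a few pieces dominate or there is some cancellation. In $L^p$ with $p$ close enough to $1$, even a little cancellation pays for all the overlap.

The accumulation of small gains over many scales is in the spirit of Dolgopyat's method as used by Dyatlov and Jin [DJ]. Varying the leading digits of $x$ to produce random slopes goes back to Ledrappier [Le]. The use of $L^1$ norms of frequency pieces to reach a prescribed projection appears in [ARW, JS], and we follow that idea in Section 7.

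## 2. Frequency pieces

Write $\hat u(\zeta)=\int u(y)e^{-i\zeta y}dy$ and $u_\xi(y)=\xi u(\xi y)$. A *filter of width* $\sigma<1/2$ is a Schwartz function $\psi$ such that $\hat\psi\ge0$, $\operatorname{spt}\hat\psi\subset[1-\sigma,1+\sigma]$, and $\int\hat\psi(u)\,du/u=1$. Note that $\psi(-y)=\overline{\psi(y)}$.

**Lemma 4.** *Let $\psi$ be a filter and $\varrho$ a probability measure on $\mathbb R$. Put*
$$\tau(R)=\int_R^\infty\|\psi_\xi*\varrho\|_1\frac{d\xi}{\xi}.$$
*If $\tau(1)<\infty$, then $\varrho$ has a density $\ell$, and*
$$\int_{\{\ell>C_\psi R\}}\ell\le4\tau(R)\qquad(R\ge1).$$
*If $\tau(R)\le MR^{-\delta}$ for all $R\ge1$, where $\delta>0$, then $\int\ell^{1+\delta/2}\le C_{\psi,\delta}(1+M)$.*

*Proof.* Define a Schwartz function $\vartheta$ of integral one by $\hat\vartheta(\zeta)=\int_{|\zeta|}^\infty\hat\psi(u)\,du/u$. Taking Fourier transforms shows that
$$\vartheta_{R'}-\vartheta_R=2\operatorname{Re}\int_R^{R'}\psi_\xi\,\frac{d\xi}\xi .$$
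So $\vartheta_R*\varrho$ converges in $L^1$. Its limit is a density $\ell$ for $\varrho$, and $\|\ell-\vartheta_R*\varrho\|_1\le2\tau(R)$. Where $\ell>2\|\vartheta\|_\infty R$, we have $\ell\le2|\ell-\vartheta_R*\varrho|$. This proves the tail bound. Summing over $R=2^j$ gives the last assertion. ∎

## 3. The decoupling inequality

Fix $0<\eta\le1/10$. For a large integer $N$, put
$$p=1+\frac{N^{-\eta}}{2\log N},\qquad \gamma=1-\frac1p,\qquad \kappa=N^{-2\eta},$$
and fix a filter $\psi$ of width $\sigma=N^{-2}$.

A *test function* on an interval $I$ is a function $h:I\to\mathbb C$ with $|h|\le1$ and $\operatorname{Lip}h\le\kappa/|I|$. Given a frequency $\xi>0$ and a finite measure $\mu$ on $\mathbb R^2$, define
$$F_I^\mu(y)=\sup_h\left|\int_{I\times\mathbb R}h(x)\,\psi_\xi(y-z)\,d\mu(x,z)\right|,
\qquad \mathcal E(\mu,I)=\|F_I^\mu\|_p^p .$$
The supremum is over test functions on $I$. The function $F_I^\mu$ is continuous.

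Let a half-open interval $J$ be divided into consecutive intervals $I_0,\dots,I_{N-1}$ of length $r$, with left endpoints $x_0,\dots,x_{N-1}$. Test functions restrict to test functions, so $F_J^\mu\le\sum_jF_{I_j}^\mu$. Hence
$$\mathcal E(\mu,J)\le N^{p-1}\sum_j\mathcal E(\mu,I_j).\tag{2}$$

Write $\mu^g$ for the image of $\mu|_{J\times\mathbb R}$ under the shear $(x,z)\mapsto(x,z+g(x))$. A random shear removes almost all of the loss in (2).

**Proposition 5.** *Let $N\ge N_0(\eta)$. Let $g:J\to\mathbb R$ be a random Lipschitz function such that*

*(i) $\xi r\operatorname{Lip}g\le N^{-4\eta}$ almost surely;*

*(ii) $\left|\mathbb E\,e^{i\xi(g(x_j)-g(x_{j'}))}\right|\le1-N^{-\eta}$ whenever $|j-j'|\ge N^{5\eta}$.*

*Then, for every finite measure $\mu$,*
$$\mathbb E\,\mathcal E(\mu^g,J)\le N^{6\eta(p-1)}\sum_j\mathcal E(\mu,I_j).$$

*Proof.* Rescaling the two coordinates multiplies both sides by the same factor. So assume $\xi=r=1$ and $x_j=j$. Adding a constant to $g$ changes neither the hypotheses nor the conclusion, so assume $g(0)=0$. Then $\operatorname{Lip}g\le\kappa^2$ and $|g|\le N$. Put
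$$a_j(y)=\int_{I_j\times\mathbb R}\psi(y-z)\,d\mu,\qquad F=\sum_jF_{I_j}^\mu .$$
Note that $|a_j|\le F_{I_j}^\mu$.

*Step 1: the shear acts by phases, up to a small relative error.* Fix a Schwartz function $\rho$ with $\hat\rho=1$ on $[-1,1]$. The function $e^{-iy}\psi(y)$ is unchanged by convolution with $\rho_\sigma$. It follows that
$$\psi(y-s)=e^{-is}\psi(y)+\int\psi(y-u)\,\Theta(u,s)\,du,\tag{3}$$
where $\Theta(u,s)=e^{i(u-s)}\big(\rho_\sigma(u-s)-\rho_\sigma(u)\big)$. For $|s|\le N$, the mean value theorem gives
$$|\Theta(u,s)|+|\partial_s\Theta(u,s)|\le\Omega(u):=CN\sigma^2(1+\sigma|u|)^{-2},$$
with $C$ absolute. For large $N$ we have $\int\Omega=2C/N\le\kappa$.

Let $h$ be a test function on $J$, so that $\operatorname{Lip}h\le\kappa/N\le\kappa^2$. On each $I_j$ the following hold.

- The function $h(x)\Theta(u,g(x))$ is bounded by $\Omega(u)$ and has Lipschitz constant at most $2\kappa^2\Omega(u)$. So it is $\Omega(u)$ times a test function.
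- The function $h(x)e^{-ig(x)}-h(j)e^{-ig(j)}$ has supremum and Lipschitz constant at most $2\kappa^2$. So it is $2\kappa$ times a test function.
- We have $|h(j)-h(0)|\le\kappa$.

Apply (3) with $s=g(x)$ and with $y-z$ in place of $y$. Integrate against $h\,d\mu$ and take the supremum over $h$. This gives
$$F_J^{\mu^g}(y)\le\Big|\sum_ja_j(y)e^{-ig(j)}\Big|+3\kappa F(y)+(\Omega*F)(y).\tag{4}$$

*Step 2: a scalar inequality.* Put $K=3N^{5\eta}$. We claim that all complex numbers $a_j$ satisfy
$$\mathbb E\Big|\sum_ja_je^{-ig(j)}\Big|^p\le(2K)^{p-1}\sum_j|a_j|^p.\tag{5}$$

Normalize so that the numbers $w_j=|a_j|$ sum to one. Call $j,j'$ *far* if $|j-j'|\ge N^{5\eta}$. Let $u$ be the sum of $w_jw_{j'}$ over ordered far pairs. Expanding the square and using (ii) gives $\mathbb E|\sum a_je^{-ig(j)}|^2\le1-N^{-\eta}u$. Since $1<p<2$, the left side of (5) is at most
$$(1-N^{-\eta}u)^{p/2}\le e^{-N^{-\eta}u/2}=N^{-(p-1)u}.$$

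For some $j$, the indices far from $j$ have total weight at most $u$. There are at most $K$ other indices. Splitting the indices into these two groups bounds the entropy:
$$-\sum_jw_j\log w_j\le\log2+\log K+u\log N.$$
By Jensen's inequality,
$$\sum_jw_j^p\ge\exp\Big((p-1)\sum_jw_j\log w_j\Big)\ge(2K)^{-(p-1)}N^{-(p-1)u}.$$
This proves (5).

*Step 3: conclusion.* Put $S=\sum_j\mathcal E(\mu,I_j)$. Hölder's inequality gives $\|F\|_p\le N^\gamma S^{1/p}\le2S^{1/p}$. By (4), (5), and the inequalities of Minkowski and Young,
$$\big(\mathbb E\,\mathcal E(\mu^g,J)\big)^{1/p}\le\big((2K)^\gamma+8\kappa\big)S^{1/p}.$$
Since $\gamma\ge N^{-\eta}/(4\log N)$, for large $N$ we have
$$8\kappa\le\gamma\log2\le(4K)^\gamma-(2K)^\gamma,\qquad 4K\le N^{6\eta}.$$
Raising to the power $p$ completes the proof. ∎

## 4. The frequency estimate for $W$

Assume that $W$ is not Lipschitz. We call the hypothesis of Theorem 1(b) the *Riemann case*, and in that case we use the Riemann integrable representative of $\phi'$.

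**Proposition 6.** *For every $A>0$ there is a filter $\psi$ with the following property. For every $G\ge0$ there is $C$ such that*
$$\|\psi_\xi*f_*\mathcal L\|_1\le C(\log\xi)^{-A}\qquad(\xi\ge2)$$
*whenever $f=W+g$ and $\operatorname{Lip}g\le G$. In the Riemann case the right side can be replaced by $C\xi^{-\delta}$, with $\delta>0$ independent of $G$.*

The proof occupies the rest of this section.

### 4.1. Translations produce nontrivial shears

Put $\beta=b\lambda=b^{1-H}>1$ and $\Lambda=\operatorname{Lip}\phi/(\beta-1)$. We have
$$W(x)=W_k(x)+\lambda^kW(b^kx),\qquad \operatorname{Lip}W_k\le\Lambda\beta^k,\tag{6}$$
where $W_k$ is the sum of the first $k$ terms. Thus, for $t\in b^{-k}\mathbb Z$, the function $W(\cdot+t)-W$ has Lipschitz constant at most $2\Lambda\beta^k$.

Define
$$U_l(x)=\lambda^{-l}\big(W(x+b^{-l})-W(x)\big)=\sum_{j=1}^l\lambda^{-j}\big(\phi(b^{l-j}x+b^{-j})-\phi(b^{l-j}x)\big)$$
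and
$$V_l(x)=b^{-l}U_l'(x)=\sum_{j=1}^l\beta^{-j}\big(\phi'(b^{l-j}x+b^{-j})-\phi'(b^{l-j}x)\big).\tag{7}$$
Then $|V_l|\le2\Lambda$ almost everywhere. Norms of periodic functions are taken over one period.

The next lemma is a variant of the classical dichotomy for the oscillation of $W$; compare [HL].

**Lemma 7.** *There is $v>0$ such that $\|V_l\|_1\ge v$ for all large $l$.*

*Proof.* The $j$-th term of $U_l$ is bounded by $\beta^{-j}\operatorname{Lip}\phi$. Therefore
$$|U_{l+k}(x)-U_l(b^kx)|\le\Lambda\beta^{-l}\qquad(k\ge0).$$

Suppose that $\|U_l\|_\infty\le\Lambda\beta^{-l}$ for every $l$. Then $|W(x+b^{-l})-W(x)|\le\Lambda b^{-l}$ for all $x$ and $l$. By continuity $W$ is Lipschitz, which we have excluded. So for some $l_0$,
$$a:=\int_0^1\big(|U_{l_0}|-\Lambda\beta^{-l_0}\big)_+>0.$$
Since $x\mapsto b^kx$ preserves Lebesgue measure modulo one, $\|U_l\|_1\ge a$ for all $l\ge l_0$.

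For an integer $M\ge1$, telescoping and Hölder continuity give
$$\Big|\frac1M\sum_{j=0}^{M-1}U_l(x+jb^{-l})\Big|\le CM^{H-1}.$$
Each translate in this average is within $M\|V_l\|_1$ of $U_l$ in $L^1$. Hence $a\le CM^{H-1}+M\|V_l\|_1$. Now fix $M$ with $CM^{H-1}\le a/2$. ∎

By (7) and the continuity of translations in $L^1$,
$$\omega(s):=\sup_l\ \sup_{|h|\le sb^{-l}}\|V_l(\cdot+h)-V_l\|_1\longrightarrow0\qquad(s\to0).$$
In the Riemann case, $\int_0^1\operatorname{osc}(\phi';[u-s,u+s])\,du\to0$ as $s\to0$. So (7) also gives
$$\omega^*(s):=\sup_l\int_0^1\operatorname{osc}\big(V_l;[u-sb^{-l},u+sb^{-l}]\big)\,du\longrightarrow0.$$

### 4.2. Scales and good intervals

Fix an integer $B\ge10/(1-H)$ and put $\eta=1/B$. We use Section 3 with $N=b^L$, where $L$ is chosen in Lemma 8 independently of $G$. It suffices to treat large $\xi$. The threshold for $\xi$, and the unnamed constants $C$ below, may depend on $N$ and $G$ but not otherwise on $g$.

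Define the integer $n$ by $N^{Hn}\le\xi<N^{H(n+1)}$. For $0\le m\le n$, let $\mathcal I_m$ be the partition of $[0,1)$ into half-open intervals of length
$$r_m=N^{m-n}.$$
Put $C_1=2\Lambda+1$, and let $k_m$ be the largest integer with
$$C_1\beta^{k_m}\xi r_m\le N^{-4\eta}.\tag{8}$$
Then $k_m$ is nonincreasing in $m$, and
$$b^{-k_m}\asymp N^{m/(1-H)-n}.\tag{9}$$

We use $k_m$ only for $\sqrt n\le m\le n/B$. By (9), uniformly in this range,
$$k_m\to\infty\quad\text{and}\quad b^{k_m}r_m\to0\qquad(\xi\to\infty).\tag{10}$$

Identify $[0,1)$ with $\mathbb R/\mathbb Z$ and put $\Gamma_m=b^{-k_m}\mathbb Z/\mathbb Z$. These groups decrease as $m$ increases. By (10), translation by $\Gamma_m$ permutes $\mathcal I_{m+1}$ when $\xi$ is large.

For $J\in\mathcal I_{m+1}$ and $t$ uniform in $\Gamma_m$, consider the random function
$$g_t(x)=f(x+t)-f(x)\qquad(x\in J).$$
Its Lipschitz constant is at most $2\Lambda\beta^{k_m}+2G\le C_1\beta^{k_m}$. So it satisfies hypothesis (i) of Proposition 5.

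Call $J$ *good* if $g_t$ also satisfies (ii), and *bad* otherwise. Explicitly, $J$ is good if
$$\big|\mathbb E_t\,e^{i\xi(f(x'+t)-f(x+t))}\big|\le1-N^{-\eta}\tag{11}$$
for all left endpoints $x<x'$ of intervals of $\mathcal I_m$ in $J$ with $x'-x\ge N^{5\eta}r_m$.

Let $\mathcal B_m$ be the union of the bad intervals of $\mathcal I_{m+1}$. By the form of (11), $\mathcal B_m$ is $\Gamma_m$-invariant.

**Lemma 8.** *Given $\varepsilon>0$, every sufficiently large $L$ has the following property. For all large $\xi$ and all $\sqrt n\le m\le n/B$, we have $|\mathcal B_m|\le\varepsilon$. In the Riemann case, $\mathcal B_m=\varnothing$.*

*Proof.* Write $k=k_m$, $r=r_m$, $w=\lfloor\eta L/4\rfloor$, and
$$\mathcal S=\{k-w,\ k-2w,\ \dots,\ k-B^2w\}.$$
For large $L$ we have $\beta^w\le N^{\eta/4}$ and $\beta^{B^2w}\ge N$. For large $\xi$, every $l\in\mathcal S$ satisfies $\|V_l\|_1\ge v$ and $2G\beta^{-l}\le\min(1,v/4)$.

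For a pair $x<x'$ as in (11), put $d=x'-x$ and
$$R_l(x,x')=\mathbb E_t\left|\frac1d\int_{x+t}^{x'+t}V_l\right|.$$

*Claim: if $R_l(x,x')\ge v/2$ for every $l\in\mathcal S$, then (11) holds.*

By the maximality in (8), we have $1<N^\eta/\beta<C_1\xi d\beta^k\le N$. So some $l\in\mathcal S$ satisfies
$$N^{-\eta/4}\le C_1\xi d\beta^l\le1.$$
Let $Z(t)$ be the exponential in (11). Then $Z(t+b^{-l})=Z(t)e^{i\Delta(t)}$, where
$$\Delta(t)=\xi d\beta^l\left(\frac1d\int_{x+t}^{x'+t}V_l+e(t)\right),\qquad |e(t)|\le2G\beta^{-l}.$$
Thus $|\Delta|\le1$ and $\mathbb E|\Delta|\ge vN^{-\eta/4}/(4C_1)$. Since $b^{-l}\in\Gamma_m$,
$$\tfrac12\mathbb E|\Delta|\le\mathbb E|Z(t+b^{-l})-Z(t)|\le2\,\mathbb E|Z-\mathbb EZ|\le2\sqrt{1-|\mathbb EZ|^2}.$$
For large $L$ it follows that
$$1-|\mathbb EZ|^2\ge\Big(\frac{v}{16C_1}\Big)^2N^{-\eta/2}\ge2N^{-\eta}.$$
This proves the claim.

*The Riemann case.* The arcs $[x+t,x+t+b^{-k})$, $t\in\Gamma_m$, tile the circle, and each contains the corresponding interval $[x+t,x'+t]$. Therefore
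$$\big|R_l(x,x')-\|V_l\|_1\big|\le\omega^*(b^{-w}).$$
For large $L$ this is at most $v/2$, so every $J$ is good.

*The general case.* Put
$$P_l(u)=\mathbb E_t|V_l(u+t)|,\qquad
Q_l(u)=\mathbb E_t\,\frac1r\int_{|h|\le Nr}|V_l(u+t+h)-V_l(u+t)|\,dh.$$
For almost every $u\in J$, each pair $x,x'$ in $J$ satisfies $|R_l(x,x')-P_l(u)|\le Q_l(u)$. Also $\int Q_l\le2N\omega(Nb^kr)$.

The function $P_l$ has average $\|V_l\|_1$ on every arc of length $b^{-k}$. Comparing $P_l$ with this moving average gives
$$\int_0^1\big|P_l-\|V_l\|_1\big|\le\omega(b^{-w}).$$

By the claim, almost every $u\in\mathcal B_m$ satisfies $|P_l(u)-\|V_l\|_1|+Q_l(u)>v/2$ for some $l\in\mathcal S$. Markov's inequality yields
$$|\mathcal B_m|\le\frac{2B^2}{v}\big(\omega(b^{-w})+2N\omega(Nb^kr)\big).$$
The first term is at most $\varepsilon/2$ for large $L$. With $L$ fixed, the second tends to zero as $\xi\to\infty$, by (10). ∎

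### 4.3. Iteration over a block of scales

For an integer $a$ with $\sqrt n\le a\le n/B^2$, define
$$X(a)=\{x:\ x\in\mathcal B_m\text{ for more than }a\text{ integers }m\in[a,Ba)\}.$$

**Lemma 9.** *There is $c>0$, independent of $G$, such that the following holds for large $\xi$. If a Borel set $Y\subset\mathbb R/\mathbb Z$ is invariant under translation by $r_a$, then*
$$\big\|\psi_\xi*f_*(\mathcal L|_{Y\setminus X(a)})\big\|_1\le Ce^{-ca}.$$

*Proof.* For a Borel set $E$, let $\mu_E$ be the image of $\mathcal L|_E$ under $x\mapsto(x,f(x))$.

If $E$ is $\Gamma_m$-invariant, then $\mathcal E(\mu_E,J+t)=\mathcal E(\mu_E^{g_t},J)$ for $J\in\mathcal I_{m+1}$ and $t\in\Gamma_m$. Translation by $t$ permutes the good intervals. Averaging over $t$ and applying Proposition 5 therefore gives
$$\sum_{J\text{ good}}\mathcal E(\mu_E,J)\le N^{6\eta(p-1)}\sum_{J\text{ good}}\ \sum_{I\in\mathcal I_m,\ I\subset J}\mathcal E(\mu_E,I).\tag{12}$$

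For $a\le m\le Ba$, let $E(m,q)$ be the set of points of $Y$ that lie in $\mathcal B_j$ for exactly $q$ integers $j\in[a,m)$. This set is $\Gamma_m$-invariant, because $\Gamma_m\subset\Gamma_j$ for those $j$ and $\Gamma_m\subset r_a\mathbb Z/\mathbb Z$. Define
$$\Sigma_m=\sum_{q\ge0}N^{-q(p-1)}\sum_{I\in\mathcal I_m}\mathcal E(\mu_{E(m,q)},I).$$

On a good $J\in\mathcal I_{m+1}$, the set $E(m+1,q)$ coincides with $E(m,q)$, and we use (12). On a bad $J$, it coincides with $E(m,q-1)$, and we use (2). The shift in $q$ absorbs the factor $N^{p-1}$ in (2). Hence
$$\Sigma_{m+1}\le N^{6\eta(p-1)}\Sigma_m .$$

For $I\in\mathcal I_a$ we have $F_I^{\mu_Y}(y)\le\int_I|\psi_\xi(y-f(x))|\,dx$. This function has integral at most $Cr_a$ and supremum at most $C\xi r_a$. So $\Sigma_a\le C(\xi r_a)^{p-1}$.

Iterate, and recall that $\eta B=1$. For $q\le a$ and $E=E(Ba,q)$ we obtain
$$\sum_{J\in\mathcal I_{Ba}}\mathcal E(\mu_E,J)\le C\big(N^{7a}\xi r_a\big)^{p-1}.\tag{13}$$

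Put $R=r_{Ba}$ and $u_J=\psi_\xi*f_*(\mathcal L|_{E\cap J})$, so that $|u_J|\le F_J^{\mu_E}$. The set $f(J)$ lies in an interval of length $CR^H$. Use Hölder's inequality on the $R^H$-neighbourhood of that interval, and the decay of $\psi$ outside it. This gives
$$\|u_J\|_1\le CR^{H\gamma}\,\mathcal E(\mu_E,J)^{1/p}+CR\,(\xi R^H)^{-1}.$$
Summing over the $1/R$ intervals $J$, with Hölder's inequality and (13), gives
$$\|\psi_\xi*f_*(\mathcal L|_E)\|_1\le C\big(N^{7a}\xi r_aR^{H-1}\big)^\gamma+C(\xi R^H)^{-1}.$$
Here
$$\xi r_aR^{H-1}\asymp N^{a-(1-H)Ba}\le N^{-9a},\qquad \xi R^H\ge N^{HBa}.$$
So the bound is at most $CN^{-2\gamma a}+CN^{-HBa}$. The sets $E(Ba,q)$, $0\le q\le a$, partition $Y\setminus X(a)$. Summing over $q$ proves the lemma. ∎

### 4.4. Proof of Proposition 6

In the Riemann case $X(a)$ is empty. Lemma 9 with $a=\lfloor n/B^2\rfloor$ and $Y=[0,1)$ gives the bound $C\xi^{-\delta}$, since $n\asymp\log\xi$.

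In the general case, apply Lemma 8 with $\varepsilon=B^{-5A-1}$. Put $a_i=B^{2i}\lceil\sqrt n\rceil$, and let $T$ be the largest integer with $a_T\le n$. For large $n$ we have $T\ge\log n/(5\log B)$.

For $0\le i<T$ put $X_i=X(a_i)$. Markov's inequality gives $|X_i|\le B\varepsilon$.

The set $X_i$ is a union of intervals of $\mathcal I_{a_i}$. It is also invariant under translation by $r_{a_{i+1}}$, because for $a_i\le m<Ba_i$ the estimate (9) gives
$$b^{-k_m}\le CN^{a_{i+1}/10-n}\le r_{a_{i+1}}.$$
Thus membership in $X_i$ depends only on the base-$N$ digits of $x$ in positions $n-a_{i+1}+1,\dots,n-a_i$. These blocks of digits are disjoint, so the sets $X_i$ are independent.

Put $Y_0=[0,1)$ and $Y_i=X_0\cap\dots\cap X_{i-1}$. Then $|Y_T|\le(B\varepsilon)^T\le n^{-A}$, and each $Y_i$ is invariant under translation by $r_{a_i}$. The sets $Y_i\setminus X_i$ for $i<T$, together with $Y_T$, partition $[0,1)$. By Lemma 9,
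$$\|\psi_\xi*f_*\mathcal L\|_1\le C\sum_{i<T}e^{-ca_i}+\|\psi\|_1\,n^{-A}\le C(\log\xi)^{-A}.\qquad∎$$

## 5. Proof of Theorem 1

*Existence and integrability.* By Proposition 6 and Lemma 4, $f=W+g$ has a local time $\ell=\ell_f$. For every $A$ and $G$, it satisfies
$$\int_{\{\ell_f>S\}}\ell_f\le C_{A,G}(\log S)^{-A}\qquad(S\ge2,\ \operatorname{Lip}g\le G).\tag{14}$$
This gives the logarithmic moments in (a). In the Riemann case, the power decay in Proposition 6 and the last part of Lemma 4 give (b).

*Rescaling.* Let $I=[jb^{-n},(j+1)b^{-n})\subset[0,1)$, where now $n\ge1$ is arbitrary. By (6),
$$f\big((j+x)b^{-n}\big)=\lambda^n\big(W(x)+g_I(x)\big),\qquad \operatorname{Lip}g_I\le\Lambda+\operatorname{Lip}g .$$
So $f_*(\mathcal L|_I)$ has density $\ell_I(y)=\beta^{-n}\ell_{W+g_I}(\lambda^{-n}y)$. By (14), with $C$ independent of $I$,
$$\int_{\{\ell_I>S\beta^{-n}\}}\ell_I\le Cb^{-n}(\log S)^{-2}.\tag{15}$$

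*Positivity.* Fix $S$ so large that the right side of (15) is at most $b^{-n}/2$. Since $\int\ell_I=b^{-n}$, we get
$$|\{\ell_I>0\}|\ge\frac{\lambda^n}{2S}.$$
Given $y=f(x)$, choose $I$ of generation $n$ with $x\in\overline I$. Up to a null set, $\{\ell_I>0\}$ lies in $\{\ell>0\}\cap B(y,C\lambda^n)$. This holds for every $n$, so no point of $f([0,1])$ is a density point of $\{\ell=0\}$. Lebesgue's density theorem completes the proof of (a). Mauldin and Simon [MS] used a similar argument for Bernoulli convolutions.

*Lower bound in (c).* Disintegrate $\mathcal L=\int\sigma_y\,dy$, where $\sigma_y$ is carried by $f^{-1}(y)$. For almost every $y$, we have $\sigma_y(I)=\ell_I(y)$ for all $b$-adic intervals $I$. By (a), $\sigma_y$ is finite and nonzero for almost every $y$ in the range.

Let $I_n(x)$ be the interval of generation $n$ containing $x$. Sum (15) over all intervals of generation $n$, with $S=\exp(n^{2/3})$. This gives
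$$\big|\{x:\ \ell_{I_n(x)}(f(x))>e^{n^{2/3}}\beta^{-n}\}\big|\le Cn^{-4/3}.$$
By the Borel–Cantelli lemma, for almost every $y$ and $\sigma_y$-almost every $x$,
$$\sigma_y(I_n(x))\le e^{n^{2/3}}\,|I_n(x)|^{1-H}\qquad\text{for all large }n.$$
Billingsley's lemma [BP, Chapter 1] gives $\dim_Hf^{-1}(y)\ge1-H$.

*Upper bound in (c).* Let $N_n(y)$ be the number of closed $b$-adic intervals of generation $n$ that meet $f^{-1}(y)$. Hölder continuity gives $\int N_n(y)\,dy\le Cb^n\lambda^n$. By the Borel–Cantelli lemma, for almost every $y$ we have $N_n(y)\le n^2b^{(1-H)n}$ for all large $n$. So the upper box dimension is at most $1-H$.

*Part (d).* Hölder continuity gives the upper bound $2-H$. By Marstrand's slicing inequality [BP, Chapter 1], almost every horizontal slice of a planar set $E$ has dimension at most $\max(0,\dim_HE-1)$. Together with (c), this gives the lower bound. ∎

## 6. Proof of Theorem 2

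We may assume $1<s<2$. Put $\eta=(s-1)/12$, and use Section 3 with $N$ large in terms of $\eta$ and $\nu$. We prove that for some $\delta>0$,
$$\int\mathcal M(e)\,d\nu(e)<\infty,\qquad\text{where}\quad
\mathcal M(e)=\int_1^\infty\xi^\delta\,\|\psi_\xi*\pi_e\mu\|_1\frac{d\xi}\xi .\tag{16}$$
Lemma 4 then gives the assertion for measures, and Frostman's lemma gives the assertion for sets.

*Reductions.* By symmetry between the coordinates, it suffices to treat the directions of the vectors $(\theta,1)$ with $|\theta|\le1$. Regard $\nu$ as a measure in the variable $\theta\in\mathbb R$. This chart is bi-Lipschitz on bounded sets, so (1) holds for centres $|\theta|\le2$ after changing $D$ and $r_0$.

Dilating a projected measure only rescales $\xi$ in (16). So we may assume $\operatorname{spt}\mu\subset[0,1)^2$. We may also replace $\pi_e\mu$ by the image $\varrho_\theta$ of $\mu$ under $(x,z)\mapsto z+\theta x$. Let $\mu_\theta$ be the image of $\mu$ under $(x,z)\mapsto(x,z+\theta x)$.

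*A random change of slope that preserves $\nu$.* For $u>0$, define a Markov kernel $P_u$ on $\operatorname{spt}\nu$ as follows. From $\theta$, move to $\theta'$ with $\nu$-density
$$\frac16\left(\frac1{\nu(B(\theta,u))}+\frac1{\nu(B(\theta',u))}\right)\mathbf 1_{|\theta-\theta'|\le u},$$
and stay at $\theta$ with the remaining probability.

The integral of $1/\nu(B(\theta',u))$ over either half of $B(\theta,u)$ is at most one, because $B(\theta',u)$ contains that half. So the probability of staying is at least $1/2$. The density is symmetric, so $P_u$ preserves $\nu$. If $|\theta|\le2$ and $u\le r_0$, then (1) shows that $u/D<|\theta'-\theta|\le u$ with probability at least $\alpha/6$.

Let $N^n\le\xi<N^{n+1}$. For $1\le m\le n$ put $u_m=N^{m-4\eta}/\xi$. For large $N$ we have $\sum_m u_m\le2N^{-4\eta}\le\min(1,r_0)$. Let $P^{(m)}$ be the average of the kernels $P_u$ over
$$u=2^{-j}u_m,\qquad 0\le j\le\log_2N.$$

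Fix $\theta\in\operatorname{spt}\nu$ with $|\theta|\le2$, and draw $\theta'$ from $P^{(m)}(\theta,\cdot)$. We check that $g(x)=(\theta'-\theta)x$ satisfies the hypotheses of Proposition 5 with $r=N^{-m}$. Hypothesis (i) holds by the choice of $u_m$.

For (ii), let $N^{5\eta}r\le d\le Nr$. Then $N^\eta\le\xi du_m\le N^{1-4\eta}$, so one of our radii $u$ has $1/2<\xi du\le1$. The variable $\Delta=\xi d(\theta'-\theta)$ vanishes with probability at least $1/2$. It satisfies $1/(2D)<|\Delta|\le1$ with probability at least $\alpha/(6+6\log_2N)$. If $\Delta'$ is an independent copy, then for large $N$,
$$1-|\mathbb Ee^{i\Delta}|^2=\mathbb E\big(1-\cos(\Delta-\Delta')\big)\ge\frac{c(\alpha,D)}{\log N}\ge2N^{-\eta}.$$
This gives (ii).

*Iteration.* For $0\le m\le n$ put
$$S_m=\int_{|\theta|\le1+u_1+\dots+u_m}\ \sum_{|I|=N^{-m}}\mathcal E(\mu_\theta,I)\,d\nu(\theta),$$
where $I$ runs over the $N$-adic intervals in $[0,1)$. The kernel $P^{(m)}$ preserves $\nu$ and moves points by at most $u_m$. So Proposition 5 gives $S_{m-1}\le N^{6\eta(p-1)}S_m$, and therefore $S_0\le\xi^{6\eta(p-1)}S_n$.

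To bound $S_n$, let $Q$ run over the $N$-adic squares of side $N^{-n}\asymp1/\xi$. Let $y_Q$ be the value of $z+\theta x$ at the centre of $Q$. For $|I|=N^{-n}$,
$$F_I^{\mu_\theta}(y)\le C\xi\sum_{Q\subset I\times\mathbb R}\mu(Q)\,(1+\xi|y-y_Q|)^{-2}.$$
The points $y_Q$ in this sum are $N^{-n}$-separated, so the factors $(1+\xi|y-y_Q|)^{-2}$ have bounded sum. Two applications of Jensen's inequality and the energy bound give
$$S_n\le C\xi^{p-1}\sum_Q\mu(Q)^p\le C\xi^{p-1}\Big(\sum_Q\mu(Q)^2\Big)^{p-1}\le C\xi^{(1-s)(p-1)}.$$
Consequently
$$\int_{|\theta|\le1}\|\psi_\xi*\varrho_\theta\|_p^p\,d\nu(\theta)\le S_0\le C\xi^{-(s-1)(p-1)/2}.$$

The measures $\varrho_\theta$ have uniformly bounded supports, so $\|\psi_\xi*\varrho_\theta\|_1\le C\|\psi_\xi*\varrho_\theta\|_p+C/\xi$. Hence the $\nu$-integral of the $L^1$ norm decays like a power of $\xi$. This proves (16). ∎

## 7. Proof of Theorem 3

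Let $M_1,M_2,\dots$ be independent random matrices with law $\sum_i p_i\delta_{A_i^T}$. Under our hypotheses the following classical facts hold. The first is due to Furstenberg and the other two to Le Page; see [BL, Part A].

- **(F1)** There is a unique stationary probability measure $\nu$ on $\mathbb P^1$, and it has no atoms. Almost surely $M_1\cdots M_n\nu\to\delta_Z$, where $Z$ has law $\nu$.
- **(F2)** There are $C,c>0$ such that, for every Lipschitz $h$ on $\mathbb P^1$ and every direction $e$,
$$\Big|\mathbb E\,h(M_n\cdots M_1e)-\int h\,d\nu\Big|\le C\exp(-cn)\,(\|h\|_\infty+\operatorname{Lip}h).$$
- **(F3)** Let $-\chi<0$ be the top Lyapunov exponent. For each $\varepsilon>0$, the probability that $\big|\log|M_n\cdots M_1e|+n\chi\big|>\varepsilon n$ decays exponentially in $n$, uniformly over unit vectors $e$.

*Step 1: $\nu$ is uniformly perfect.* Choose $l_0\in(0,1)$ so small that every arc of length at most $l_0$ has $\nu$-measure at most $1/3$, and has image of length at most $1$ under each $(A_i^T)^{-1}$.

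Let $I_1\subset I_2\subset I_3$ be concentric arcs of radii $r/D$, $r/\sqrt D$ and $r$, where $r\le l_0/2$. Put $G_n=M_1\cdots M_n$. Let $T$ be the first time at which $G_n^{-1}I_2$ has length at least $l_0$. If $T<\infty$, that length lies in $[l_0,1]$.

An arc $(a,a')$ carries the projectively invariant Hilbert metric
$$\frac{\sin(a'-a)}{\sin(x-a)\sin(a'-x)}\,dx\ \ge\ \sin(a'-a)\,dx .$$
Direct integration shows that $I_1$ has length $O(D^{-1/2})$ in the metric of $I_2$. Likewise, $I_3^c$ has length $O(D^{-1/2})$ in the metric of $I_2^c$. By invariance, $G_T^{-1}I_1$ and $G_T^{-1}I_3^c$ have ordinary length $O(D^{-1/2}/\sin l_0)$. Fix $D$ so large that this is at most $l_0$. Then, on $\{T<\infty\}$,
$$\nu(G_T^{-1}I_1)\le\tfrac13,\qquad \nu(G_T^{-1}I_3)\ge\tfrac23 .$$

For each arc $I$, the sequence $\nu(G_n^{-1}I)$ is a bounded martingale. By (F1), its limit is almost surely $0$ or $1$. On $\{T=\infty\}$ the martingale for $I_1$ never exceeds $1/3$, so its limit is $0$. Optional stopping gives
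$$\nu(I_1)\le\tfrac13\,\mathbb P(T<\infty)\le\tfrac12\,\nu(I_3).$$
This is (1). Hence (16) holds for $\mu$ and $\nu$.

*Step 2: from almost every direction to every direction.* For $v\in\mathbb R^2$ put
$$\Psi(v)=\int_1^2\|\psi*\pi_{uv}\mu\|_1\,\frac{du}u .$$
This function is even and bounded. It is Lipschitz because $\mu$ has compact support. Changing variables gives
$$\Psi(\xi e)=\int_\xi^{2\xi}\|\psi_u*\pi_e\mu\|_1\,\frac{du}u .\tag{17}$$
Self-affinity and the triangle inequality give $\Psi(v)\le\sum_ip_i\Psi(A_i^Tv)$. Iterating,
$$\Psi(\xi e)\le\mathbb E\,\Psi(\xi M_n\cdots M_1e).\tag{18}$$

Put $\varepsilon=c/8$, with $c$ as in (F2). For large $\xi$, let
$$n=\Big\lfloor\frac{\log\xi}{\chi+2\varepsilon}\Big\rfloor,\qquad R=\exp(\varepsilon n),\qquad h(e)=\sup_{R\le u\le R^4}\Psi(ue).$$
By (17), $h\le R^{-\delta}\mathcal M$, so $\int h\,d\nu\le CR^{-\delta}$. Also $\operatorname{Lip}h\le CR^4$.

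By (F3), the length of $\xi M_n\cdots M_1e$ lies in $[R,R^4]$ outside an event of probability at most $C\exp(-c'n)$. Now (18) and (F2) give, uniformly in $e$,
$$\Psi(\xi e)\le CR^{-\delta}+CR^4\exp(-cn)+C\exp(-c'n)\le C\xi^{-\delta'}$$
for some $\delta'>0$.

Summing (17) over dyadic intervals shows that the power-decay hypothesis of Lemma 4 holds for every $\pi_e\mu$, with constants independent of $e$. This proves Theorem 3. ∎
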